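\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\let\scr=\mathcal
\def\X{\mathfrak X}\def\Y{\mathfrak Y}\def\Z{\mathfrak Z}\def\W{\mathfrak W}
\def\fS{\mathfrak S}\def\fT{\mathfrak T}\def\fU{\mathfrak U}\def\fV{\mathfrak V}
\def\sO{\mathcal O}\def\sI{\mathcal I}
\def\N{\mathbb N}\def\ZZ{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}\def\PP{\mathbb P}\def\G{\mathbb G}
\def\KH{K\mskip -1mu H}
\def\HH{\mathrm{HH}}\def\HC{\mathrm{HC}}\def\HP{\mathrm{HP}}
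\def\QCoh{\mathrm{QCoh}}\def\Perf{\mathrm{Perf}}\def\Mod{\mathrm{Mod}}\def\Ind{\mathrm{Ind}}
\def\GL{\mathrm{GL}}\def\id{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\title{Pro-cdh descent and Weibel's conjecture for Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that algebraic $K$-theory satisfies pro-cdh descent, and that every truncating invariant satisfies cdh descent, on all noetherian algebraic stacks of finite cohomological dimension. In characteristic zero this allows arbitrary affine stabilizers. We deduce a sharp vanishing theorem for the negative $K$-groups of such stacks of finite type over a field of characteristic zero. It contains Weibel's conjecture for actions of reductive groups, and it gives the correct bound for unipotent groups, for which the conjecture is false. The proof of descent uses neither derived blowups nor local quotient presentations.
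\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y\to X$ be a proper morphism of noetherian schemes that is an isomorphism outside a closed subscheme $Z\subset X$. Algebraic $K$-theory has no Mayer--Vietoris sequence for $Y$ and $Z$, and there are two ways to repair this. One can replace $K$ by Weibel's homotopy $K$-theory
\[
\KH(X)=\lvert K(\Delta^\bullet\times X)\rvert .
\]
The resulting statement, \emph{cdh descent}, is due to Haesemeyer \cite{Hae} and Cisinski \cite{Cis}, and Land and Tamme extended it to all truncating invariants \cite{LT}. Or one can keep $K$ and replace $Z$ by the tower of its infinitesimal neighborhoods. This gives the \emph{pro-cdh descent} theorem of Kerz, Strunk, and Tamme \cite{KST}. They used it to prove Weibel's conjecture \cite{Wei} that $K_{-n}(X)=0$ for $n>\dim X$, which was known earlier for varieties in characteristic zero \cite{CHSW}.

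The study of these questions for stacks began with Hoyois \cite{Hoy}. He proved cdh descent on quotients by linearizable actions of linearly reductive groups, for a variant of $\KH$ that is made invariant under vector bundle torsors by construction. Later work dealt with $K$ and with Weibel's $\KH$, but for stacks whose stabilizers are all \emph{nice}, that is, extensions of tame finite groups by groups of multiplicative type. In that setting, Hoyois and Krishna proved descent and vanishing for $\KH$ \cite{HK}, Bachmann, Khan, Ravi, and Sosnilo proved pro-cdh descent and Weibel's conjecture \cite{BKRS}, and Elmanto and Sosnilo proved cdh descent for truncating invariants \cite{ES} (see also \cite{Khan}). These arguments reduce locally to quotients of affine schemes by linearly reductive groups, and niceness ensures that this local structure survives a blowup. It does not survive in general: after blowing up the origin in $[\A^2/\GL_2]$, the stabilizer of the closed point is a Borel subgroup. Thus $\GL_n$-equivariant $K$-theory and most moduli stacks of sheaves were left out.

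We remove the restriction on stabilizers, and we determine the form that Weibel's conjecture takes without it.

Some terminology is needed to state the results. A noetherian algebraic stack $\X$ has \emph{finite cohomological dimension} if there is an integer $\delta$ such that $H^i(\X,F)=0$ for all $i>\delta$ and all quasi-coherent sheaves $F$. This holds for every noetherian $\Q$-stack with affine stabilizers, and in any characteristic for noetherian stacks with nice stabilizers \cite{DG,HR15}. It also holds for the noetherian stacks considered in \cite{Hoy}. An \emph{abstract blowup square} is a cartesian square
\begin{equation}\label{eqn:abs}
\begin{tikzcd}
\W \ar[r,hook]\ar[d] & \Y\ar[d,"f"]\\ \Z\ar[r,hook] & \X
\end{tikzcd}
\end{equation}
in which $\Z$ is a closed substack and $f$ is proper, representable, and an isomorphism over $\X\smallsetminus\Z$. We write $\Z_r$ and $\W_r$ for the closed substacks defined by the $r$th powers of the ideals of $\Z$ and $\W$.

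Following \cite{LT}, a localizing invariant $E$ is \emph{$\ell$-connective} if, for all $n\geq1$ and every map $A\to B$ of connective dg algebras with $n$-connective fiber, the fiber of $E(A)\to E(B)$ is $(n+\ell)$-connective. We call $E$ \emph{connective} if this holds for some $\ell\in\ZZ$; examples are $K$, $\mathrm{THH}$, and $\mathrm{TC}$. It is \emph{truncating} if this holds for all $\ell$, or equivalently if $E(A)\simeq E(\pi_0A)$ for all connective $A$. Examples are $\KH$, the fiber of $K\to\mathrm{TC}$, and periodic cyclic homology in characteristic zero \cite[\S3]{LT}.

If $\X$ is noetherian of finite cohomological dimension, then $\QCoh(\X)$ is dualizable (Theorem~\ref{thm:stack}), and we define $E(\X)=E(\QCoh(\X))$ using Efimov's extension of $E$ \cite{Ef}. This is the usual $E(\Perf(\X))$ whenever $\QCoh(\X)$ is compactly generated. That is the case for the stacks in \cite{Hoy,BKRS}, and for $[X/G]$ when $G$ is a linear algebraic group in characteristic zero and $X$ is a normal variety or a quasi-projective scheme with linearized action \cite{HR17}.

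\begin{theorem}[Pro-cdh descent]\label{thm:pro}
Let $E$ be a connective localizing invariant, for example $K$-theory, and let \eqref{eqn:abs} be an abstract blowup square with $\X$ noetherian of finite cohomological dimension. Let $\Phi_r$ be the total cofiber of the square
\[
\begin{tikzcd}
E(\X)\ar[r]\ar[d] & E(\Z_r)\ar[d]\\ E(\Y)\ar[r] & E(\W_r)\rlap.
\end{tikzcd}
\]
Then the tower $\{\pi_i\Phi_r\}_r$ is pro-zero for every $i\in\ZZ$. If $f$ is the blowup of $\X$ in $\Z$, then for every $i$ there is even a constant $c$ such that $\pi_i\Phi_{r+c}\to\pi_i\Phi_r$ is zero for all $r$.
\end{theorem}

In particular, there is a long exact sequence of pro-abelian groups
\begin{equation}\label{eqn:les}
\dotsb\to\{E_{i+1}(\W_r)\}\to E_i(\X)\to E_i(\Y)\oplus\{E_i(\Z_r)\}\to\{E_i(\W_r)\}\to\dotsb.
\end{equation}
The last assertion of the theorem is an Artin--Rees property, which we have not seen stated even for schemes.

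\begin{theorem}[Cdh descent]\label{thm:cdh}
On noetherian algebraic stacks of finite cohomological dimension, every truncating invariant inverts nilpotent closed immersions and takes Nisnevich squares and abstract blowup squares to cartesian squares.
\end{theorem}

Levy and Sosnilo \cite{LS} recently proved nil-invariance for a large class of quasi-geometric stacks with enough perfect complexes. That part of Theorem~\ref{thm:cdh} is new only in that nothing is assumed about perfect complexes or the diagonal.

Now let $\X$ be a nonempty stack of finite type over a field of characteristic zero, with affine stabilizers. For $x\in\lvert\X\rvert$, let $G_x$ be the stabilizer of a geometric point over $x$ and $R_uG_x$ its unipotent radical. Put
\[
d(\X)=\max_x\,(\dim_x\X+\dim G_x),\qquad e(\X)=\max_x\,(\dim_x\X+\dim G_x+\dim R_uG_x).
\]
Then $0\leq d(\X)\leq e(\X)$, and $d(\X)$ is at most the dimension of any smooth atlas. For a scheme, both numbers are the dimension.

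\begin{theorem}[Vanishing]\label{thm:weibel}
Let $\X$ be a nonempty algebraic stack of finite type over a field $k$ of characteristic zero, with affine stabilizers. Let $d=d(\X)$ and $e=e(\X)$.
\begin{enumerate}
\item $\KH_{-n}(\X)=0$ for $n>d$.
\item For $n\geq e$ and $s\geq0$, the maps $K_{-n}(\X)\to K_{-n}(\A^s\times\X)$ and $K_{-n}(\X)\to\KH_{-n}(\X)$ are isomorphisms.
\item $K_{-n}(\X)=0$ for $n>\max(d,e-1)$.
\item $\KH(\X)\to\KH(\fV)$ is an equivalence for every torsor $\fV\to\X$ under a vector bundle. Consequently, over the base $k$, the invariant constructed in \cite{Hoy} is Weibel's $\KH$.
\end{enumerate}
The bound in \textup{(3)} is optimal for every pair $0\leq d\leq e$.
\end{theorem}

\begin{corollary}[Weibel's conjecture for reductive groups]\label{cor:weibel}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item If a reductive $k$-group $G$ acts on an algebraic space $X$ of finite type over $k$, then $K_{-n}([X/G])=0$ for $n>\dim X$.
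\item If $\X$ is as in Theorem~\ref{thm:weibel} and its closed points have reductive stabilizers, then $K_{-n}(\X)=0$ for $n>d(\X)$.
\end{enumerate}
\end{corollary}

Part (2) applies when $\X$ has a good moduli space. Reductivity cannot be omitted: the classifying stack of $\G_a^u$ over $k[\epsilon]/(\epsilon^2)$ has a zero-dimensional smooth atlas, but its group $K_{1-u}$ is nonzero for every $u\geq1$ (Example~\ref{ex:sharp}).

Let us comment on the proof of Theorem~\ref{thm:pro}. The arguments of \cite{KST,BKRS} compare the blowup of an ideal $\sI$ with a derived blowup, which requires a vector bundle surjecting onto $\sI$. We use instead the algebra $A_m$ of matrices $(a_{ij})_{0\leq i,j\leq m}$ with $a_{ij}\in\sI^{\max(i-j,0)}$. It is canonical, and hence defined on any stack. It lies between $\X$ and its blowup $\Y$, in the sense that there are functors
\[
\QCoh(\X)\longleftarrow\Mod_{A_m}\longrightarrow\QCoh(\Y).
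\]
The first is a localization. The second is a localization up to an error whose connectivity tends to infinity with $m$. Localizations satisfy excision, so the theorem follows if highly connected errors have a highly connected effect on $E$. We prove this by expressing the effect in terms of connective rings, and this is where the cohomological dimension enters.

\begin{remark}
We make no claim about stacks of infinite cohomological dimension, such as $\mathbf B\GL_2$ in positive characteristic. Theorem~\ref{thm:weibel} is restricted to characteristic zero because its proof uses resolution of singularities. Over a field of positive characteristic, finite cohomological dimension forces affine stabilizers to be nice \cite{HR15}, and for stacks with affine diagonal the vanishing theorem is then in \cite{BKRS}.
\end{remark}

\subsection*{Outline}
In \S\ref{sec:approx}, we prove a connectivity theorem for localizing invariants of dualizable $\infty$-categories with a $t$-structure.

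In \S\ref{sec:stacks}, we verify its hypotheses for stacks of finite cohomological dimension.

In \S\ref{sec:excision}, we derive an excision criterion and the nil-invariance of truncating invariants.

In \S\ref{sec:blowup}, we study the algebras $A_m$ and prove Theorems \ref{thm:pro} and~\ref{thm:cdh}.

In \S\ref{sec:weibel}, we prove Theorem~\ref{thm:weibel} and Corollary~\ref{cor:weibel}.

\subsection*{Notation and terminology}
Stacks and stable $\infty$-categories are over a fixed commutative ring, which may be taken to be $\ZZ$ until \S\ref{sec:weibel}. A localizing invariant is a functor from small idempotent complete stable $\infty$-categories over this ring to spectra that takes exact sequences to fiber sequences. It need not preserve filtered colimits. Grading is homological, and $\hom$ denotes the mapping complex.

Stacks and algebraic spaces are quasi-separated. We write $\QCoh(\X)$ for the stable $\infty$-category of quasi-coherent complexes, and ``sheaf'' means an object of its heart. Tensor products, pullbacks, and pushforwards are derived. Products of ideals are classical, and so are fiber products of stacks unless we say otherwise. For an associative algebra $A$ in $\QCoh(\X)$, we write $\Mod_A$ for the $\infty$-category of left $A$-modules and $E(A)$ for $E(\Mod_A)$.

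\section{Approximable $\infty$-categories}\label{sec:approx}

A functor $u^*\colon\scr C\to\scr C'$ between presentable stable $\infty$-categories is \emph{strongly continuous} if it has a right adjoint $u_*$ that preserves colimits. We call it \emph{monadic} if in addition $u_*$ is conservative, or equivalently if the image of $u^*$ generates $\scr C'$. We use the following results of \cite{Ef}, whose proofs apply equally over a base ring.
\begin{itemize}
\item $\scr C$ is dualizable if and only if $\colim\colon\Ind(\scr C)\to\scr C$ has a left adjoint $\hat y$. This functor is then fully faithful, takes values in $\Ind(\scr C^{\omega_1})$, and commutes with strongly continuous functors.
\item $\scr C$ is dualizable if and only if it satisfies (AB6): for every family of filtered diagrams $(M_{i,j})_{j\in J_i}$, the map $\colim_{(j_i)}\prod_iM_{i,j_i}\to\prod_i\colim_jM_{i,j}$ is an equivalence.
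\item A localizing invariant extends uniquely along $\Ind$ to a functor on dualizable $\infty$-categories and strongly continuous functors that takes exact sequences to fiber sequences.
\end{itemize}
By the second criterion, the target of a monadic functor with dualizable source is dualizable.

All our $t$-structures are assumed to be compatible with filtered colimits and such that an object with vanishing homotopy objects is zero. For $P\in\scr C$ and $a\in\ZZ$, we write $\pd P\leq a$ if $\hom(P,M)$ is $(-a)$-connective for all $M\in\scr C_{\geq0}$.

\begin{definition}\label{def:approx}
Let $N\geq 0$. A dualizable $\infty$-category $\scr C$ with a $t$-structure is \emph{$N$-approximable} if, for every $M\in\scr C_{\geq0}$, there is a map $P\to M$ that is an epimorphism on $\pi_0$, with $P\in\scr C_{\geq0}$ and $\pd P\leq N$.
\end{definition}

This is in the spirit of Neeman's approximability \cite{Nee} and of the $c$-structures of \cite{LS}, but $P$ need not be built from compact objects.

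\begin{lemma}\label{lem:monad}
Let $\scr C$ be $N$-approximable and let $v^*\colon\scr C\to\scr Q$ be monadic, with $v_*v^*$ right $t$-exact. Then $\scr Q$ has a $t$-structure for which $v_*$ is $t$-exact, $\scr Q_{\geq0}$ is generated under colimits by $v^*(\scr C_{\geq0})$, and $\scr Q$ is $N$-approximable.
\end{lemma}

\begin{proof}
The subcategory $v_*^{-1}(\scr C_{\geq0})$ is presentable and closed under colimits and extensions, so it is the connective part of a $t$-structure \cite[Proposition 1.4.4.11]{HA}. The bar resolution shows that it is generated under colimits by $v^*(\scr C_{\geq0})$. Hence $M$ is coconnective if and only if $v_*M$ is. If $M$ is connective and $P\to v_*M$ is as in Definition~\ref{def:approx}, then so is the adjoint map $v^*P\to M$.
\end{proof}

\begin{theorem}\label{thm:conn}
Let $\scr C$ be $N$-approximable, let $u^*\colon\scr C\to\scr C'$ be monadic, and let $F=\fib(\id\to u_*u^*)$. Suppose that $F(\scr C_{\geq0})\subset\scr C_{\geq n}$ for some $n>N$. If $E$ is $\ell$-connective, then the fiber of $E(\scr C)\to E(\scr C')$ is $(n-N+\ell-2)$-connective.
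\end{theorem}

As in \cite{ES,LS}, the proof passes to Calkin categories. Let $\scr C$ be dualizable and let $\scr T\subset\scr C$ be a small thick subcategory that is closed under $M\mapsto M^{\oplus\N}$ and satisfies $\hat y(\scr C)\subset\Ind(\scr T)$. Then $\hat y\colon\scr C\to\Ind(\scr T)$ is fully faithful and strongly continuous. The quotient has the form $\Ind(\scr K)$, where $\scr K$ is generated as a thick subcategory by the image of $\scr T$. If $P,Q\in\scr T$ and $\hat yQ$ is the ind-object $(Q_i)$, then
\begin{equation}\label{eqn:calk}
\hom_{\scr K}(P,Q)\simeq\colim_i\hom_{\scr C}(P,Q/Q_i),
\end{equation}
where $Q/Q_i$ denotes the cofiber. The Eilenberg swindle gives $E(\scr T)=0$, so $E(\scr C)\simeq\Omega E(\scr K)$. This is natural for strongly continuous functors that preserve the chosen subcategories. We call $\scr K$ the \emph{Calkin category} of $(\scr C,\scr T)$.

The next lemma adapts an argument of \cite{ES}.

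\begin{lemma}\label{lem:many}
Let $\scr A\to\scr A'$ be a functor of small dg categories with connective mapping complexes. Suppose that it is bijective on objects and that its fibers on mapping complexes are $n$-connective, $n\geq1$. If $E$ is $\ell$-connective, then the fiber of $E(\Perf(\scr A))\to E(\Perf(\scr A'))$ is $(n+\ell-1)$-connective.
\end{lemma}

\begin{proof}
Let $G$ be the direct sum of countably many copies of each representable $\scr A$-module, and let $\scr T$ be the thick subcategory it generates. The associated Calkin category is generated by $G$, so it is $\Perf(A)$ with $A=\colim_i\hom(G,G/G_i)$, where $G_i$ runs over the finite subsums. Each $\hom(G,G/G_i)$ is a product of sums of mapping complexes of $\scr A$. Hence $A$ is connective, and the map from $A$ to the analogous algebra $A'$ has $n$-connective fiber. The map in the statement is $\Omega E(A)\to\Omega E(A')$.
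\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
\emph{Step 1: Calkin categories.} Choose a small thick subcategory $\scr S\subset\scr C$ that contains $\scr C^{\omega_1}$, is closed under $\tau_{\geq0}$ and $M\mapsto M^{\oplus\N}$, and contains an object $P$ as in Definition~\ref{def:approx} for each of its connective objects $M$. One obtains it as the union of an increasing sequence of small subcategories. Let $\scr P$ be the set of connective objects $P\in\scr S$ with $\pd P\leq N$, and let $\scr T$ be the thick subcategory generated by $\scr P$. Both are closed under $M\mapsto M^{\oplus\N}$. A map between objects of $\scr P$ will be called a \emph{cover} if it is an epimorphism on $\pi_0$. Covers are closed under composition, and the fiber of a cover is in $\scr P$.

Every $M\in\scr S_{\geq0}$ is a sequential colimit of objects of $\scr T$. Indeed, start with $T_0=0$. Given $T_j\to M$ with $j$-connective cofiber, choose $P\in\scr P$ and a map $P[j]\to M/T_j$ that is an epimorphism on $\pi_j$, and put $T_{j+1}=M\times_{M/T_j}P[j]$. Then $\colim_jM/T_j=0$.

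We claim that $\hat y(\scr C)\subset\Ind(\scr T)$. It suffices to show that every map $S\to\hat yM$ with $S\in\scr S$ factors through an object of $\scr T$. Write $\hat yM$ as a filtered colimit in $\Ind(\scr S)$ of objects $M_i\in\scr S$. The counit maps $\hat yM_i\to M_i$ induce an equivalence on colimits, so our map factors as $S\to\hat yM_i\to M_i\to\hat yM$. Since $M_i=\colim_j\tau_{\geq-j}M_i$ and $\hat y$ preserves colimits, the previous paragraph shows that $S\to\hat yM_i$ factors through $\hat yT$ for some $T\to M_i$ with $T\in\scr T$. The composite $\hat yT\to M_i$ factors through $T$, which proves the claim.

Let $\scr T'\subset\scr C'$ be the thick subcategory generated by $u^*\scr P$. As the image of $u^*$ generates $\scr C'$, we also have $\hat y(\scr C')\subset\Ind(\scr T')$. We obtain a functor of Calkin categories $\scr K\to\scr K'$.

The functor $\colim\colon\Ind(\scr S)\to\scr C$ is $t$-exact, so $\hat y$ is right $t$-exact. For $Q\in\scr P$, we may therefore take the $Q_i$ in \eqref{eqn:calk} to lie in $\scr S_{\geq0}$. This has two consequences for $P,Q\in\scr P$.
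\begin{enumerate}
\item[(a)] The fiber $\Psi(P,Q)$ of $\hom_{\scr K}(P,Q)\to\hom_{\scr K'}(u^*P,u^*Q)$ is $(n-N)$-connective.
\item[(b)] For $j>0$, every element of $\pi_{-j}\hom_{\scr K}(P,Q)$ is killed by some cover $P'\to P$.
\end{enumerate}
For (a), note that $\Psi(P,Q)=\colim_i\hom(P,F(Q/Q_i))$. For (b), represent the element by a map $P\to(Q/Q_i)[j]$. Its fiber $M$ is connective and $M\to P$ is an epimorphism on $\pi_0$, so we can take $P'\to M$ as in Definition~\ref{def:approx}. By (a), the negative homotopy groups of these mapping complexes are the same in $\scr K$ and $\scr K'$. Thus (b) also holds in $\scr K'$.

\emph{Step 2: a presentation of $\scr K$.} The following argument is modeled on the Gabriel--Quillen embedding. Let $\scr A$ be the dg category with set of objects $\scr P$ and mapping complexes $\tau_{\geq0}\hom_{\scr K}(P,Q)$, and let $h_P$ be the right $\scr A$-module represented by $P$. Extension of scalars is a functor $L$ from right $\scr A$-modules to $\Ind(\scr K)$. Its right adjoint $R$ preserves colimits, and $RLh_Q=\hom_{\scr K}(-,Q)$.

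For a cover $p\colon P_1\to P_0$ with fiber $P_2$, let $C_p$ be the total cofiber of $h_{P_2}\to h_{P_1}\to h_{P_0}$. It is compact and killed by $L$. The long exact homotopy sequence shows that $C_p$ is discrete, and more precisely that
\[
C_p=\coker(\pi_0h_{P_1}\to\pi_0h_{P_0})\subset\pi_{-1}\hom_{\scr K}(-,P_2).
\]
Let $\scr N$ be the localizing subcategory generated by the modules $C_p$.

Call a discrete module $V$ \emph{effaceable} if every element of every $V(P)$ is killed by a cover. Effaceable modules are closed under submodules and, since covers compose, under direct sums. By (b), each $C_p$ is effaceable. An element of $V(P_0)$ killed by $p$ is in the image of a map $C_p\to V$. Hence an effaceable module $V=V_0$ gives rise to short exact sequences $0\to V_{j+1}\to F_j\to V_j\to0$, where $F_j$ is a sum of modules $C_p$ and $V_{j+1}$ is effaceable. The maps in the sequence $V_0\to V_1[1]\to V_2[2]\to\dotsb$ have their fibers in $\scr N$, and its colimit is zero. So every effaceable module is in $\scr N$.

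The cofiber of $h_Q\to RLh_Q$ is $\tau_{<0}\hom_{\scr K}(-,Q)$. It is the colimit of its bounded truncations, and its homotopy modules are effaceable by (b), so it lies in $\scr N$. It follows that the cofiber of $V\to RLV$ is in $\scr N$ for every module $V$. Therefore $\scr N$ is the kernel of $L$, and $L\to LRL$ is an equivalence. As the image of $L$ generates, $R$ is fully faithful. We have shown that
\[
\scr N^\omega\to\Perf(\scr A)\to\scr K
\]
is an exact sequence, where $\scr N^\omega$ is the thick subcategory generated by the $C_p$.

\emph{Step 3: comparison.} Step 2 applies equally to the dg category $\scr A'$ with set of objects $\scr P$ and mapping complexes $\tau_{\geq0}\hom_{\scr K'}(u^*P,u^*Q)$, using the same covers. By (a), the fiber of $\scr A(P,Q)\to\scr A'(P,Q)$ is $\Psi(P,Q)$. The module $\Psi(-,Q)$ is the restriction of an exact functor on $\scr K$, so $\hom(C_p,\Psi(-,Q))=0$. In other words, $\hom(C_p,h_Q)\to\hom(C'_p,h'_Q)$ is an equivalence, where primes denote the corresponding $\scr A'$-modules. Hence $\scr N^\omega\to\scr N'^\omega$ is fully faithful. Its image contains the generators, so it is an equivalence.

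Thus the fiber of $E(\scr K)\to E(\scr K')$ agrees with that of $E(\Perf(\scr A))\to E(\Perf(\scr A'))$, which is $(n-N+\ell-1)$-connective by Lemma~\ref{lem:many}. Looping once gives the theorem.
\end{proof}

\section{Stacks of finite cohomological dimension}\label{sec:stacks}

In this section, $\X$ is a noetherian stack of cohomological dimension at most $\delta$. The $t$-structure on $\QCoh(\X)$ is left and right complete and compatible with filtered colimits. If $f\colon\Y\to\X$ is representable and of finite type, then $f_*$ preserves colimits, has finite cohomological amplitude, and satisfies base change and the projection formula \cite{HR17}. In particular, $\Y$ again has finite cohomological dimension.

\begin{theorem}\label{thm:stack}
The $\infty$-category $\QCoh(\X)$ is dualizable and $N$-approximable for some $N$.
\end{theorem}

We first show that a smooth atlas is descendable in the sense of Mathew. The idea of proving this with countably generated sheaves is due to Hall \cite{Hall}. We give the argument since we assume nothing about the diagonal. Countable generation and Tor-amplitude are tested on a smooth affine atlas.

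\begin{lemma}\label{lem:pd}
Let $F\in\QCoh(\X)$ be bounded, with countably generated homotopy sheaves. Then $F$ is a sequential colimit of bounded coherent complexes. If $F$ has Tor-amplitude $\leq a$, then $\pd F\leq a+\delta+1$.
\end{lemma}

\begin{proof}
A sheaf is the filtered union of its coherent subsheaves, so a countably generated sheaf is the union of a sequence of them. In general, write $F$ as the fiber of a map $F''\to F'[j]$, where $F'$ is the top homotopy sheaf of $F$. By induction, $F''$ is the colimit of a sequence of bounded coherent complexes. Maps out of such complexes commute with filtered colimits of sheaves. After passing to a subsequence, $F''\to F'[j]$ is therefore the colimit of a map of sequences, and we take fibers.

Suppose that $F=\colim_iF_i$ has Tor-amplitude $\leq a$. We may replace $F_i$ by $\tau_{\leq a}F_i$. Let $G$ be a sheaf. The sheaves $\scr E\mathit{xt}^q(F_i,G)$ are quasi-coherent and commute with smooth pullback. We claim that they form a pro-zero tower for $q>a$.

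On an affine atlas, represent $(F_i)$ by a sequence of bounded below complexes $P^{(i)}$ of finite free modules, and put $C_i=\coker(P^{(i)}_{a+1}\to P^{(i)}_a)$. Then $\Ext^q(F_i,G)=\Ext^{q-a}(C_i,G)$ for $q>a$. The module $\colim_iC_i$ is flat by the assumption on Tor-amplitude. By Lazard's theorem, $C_i\to C_j$ factors through a free module for $j\gg i$, which proves the claim.

By the local-to-global spectral sequence, the tower $\{\Ext^q_\X(F_i,G)\}$ is pro-zero for $q>a+\delta$. The Milnor sequence shows that $\hom(F,G)$ is $(-a-\delta-1)$-connective. The same follows for any connective $G$ from its Postnikov tower.
\end{proof}

Fix a smooth surjection $p\colon U\to\X$ with $U$ affine, and let $I$ be the fiber of $\sO_\X\to p_*\sO_U$.

\begin{lemma}\label{lem:desc}
We have $\pd p_*\sO_U\leq\delta+1$. The identity functor of $\QCoh(\X)$ is a retract of an iterated extension of the functors $M\mapsto p_*p^*(I^{\otimes j}\otimes M)$, $0\leq j\leq\delta+1$.
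\end{lemma}

\begin{proof}
After pullback to $U$, the complex $p_*\sO_U$ is the cohomology of the structure sheaf of $U\times_\X U$. It is bounded. Its homotopy modules are countably generated, as one sees from an étale hypercover by affine schemes of finite type over $U$. The complexes $I^{\otimes j}$ have the same two properties.

Since $p$ is faithfully flat, for any sheaf $G$ the complex $p_*\sO_U\otimes G=p_*p^*G$ is coconnective and $G$ injects into its $\pi_0$. This remains true after base change to $U$. Thus $p_*\sO_U$ has Tor-amplitude $\leq0$, and $I^{\otimes j}$ has Tor-amplitude $\leq-j$. Lemma~\ref{lem:pd} gives the first assertion, and also $\pd I^{\otimes\delta+2}\leq-1$. So the map $I^{\otimes\delta+2}\to\sO_\X$ is null, and $\sO_\X$ is a retract of its cofiber. This cofiber is an iterated extension of the objects $p_*\sO_U\otimes I^{\otimes j}$, $0\leq j\leq\delta+1$.
\end{proof}

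\begin{proof}[Proof of Theorem~\ref{thm:stack}]
Consider the exact endofunctors $H$ of $\QCoh(\X)$ such that (AB6) holds for all families of the form $H(M_{i,j})$. They form a thick subcategory. It contains every functor that factors through $p_*$, because $p_*$ preserves limits and colimits and $\QCoh(U)$ satisfies (AB6). By Lemma~\ref{lem:desc} it contains the identity, so $\QCoh(\X)$ is dualizable.

For $a\geq0$, call $M$ \emph{$a$-good} if for every $j\in\ZZ$ there is a map $P\to M$ with $\pd P\leq j+a$ and with $(j+1)$-connective cofiber. This property is preserved by shifts and direct sums.

The cofiber of a map $M_1\to M_2$ between $a$-good objects is $2a$-good. To see this, choose $P_1\to M_1$ for the integer $j-1$ and $P_2\to M_2$ for the integer $j+a$. The map $P_1\to M_2/P_2$ is null, so $P_1\to M_2$ lifts to $P_2$. Then $P_2/P_1\to M_2/M_1$ is the required map. A retract of an $a$-good object $M$ is also $2a$-good, since it is the cofiber of an endomorphism of $M^{\oplus\N}$.

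Let $c$ bound the cohomological amplitude of $p_*$. Represent a bounded below object $L\in\QCoh(U)$ by a bounded below complex of free modules, and let $L'$ be its subcomplex in degrees $\leq j+c$. Then $p_*L'\to p_*L$ has $(j+1)$-connective cofiber, and $\pd p_*L'\leq j+c+\delta+1$. So $p_*L$ is $(c+\delta+1)$-good.

By Lemma~\ref{lem:desc}, there is now a single $N$ such that every connective $M$ is $N$-good. The case $j=0$ gives the map required in Definition~\ref{def:approx}.
\end{proof}

\section{Excision and nil-invariance}\label{sec:excision}

Consider a commutative square of dualizable $\infty$-categories and strongly continuous functors
\begin{equation}\label{eqn:square}
\begin{tikzcd}
\scr A\ar[r,"f^*"]\ar[d,"i^*"'] & \scr B\ar[d,"j^*"]\\ \scr A'\ar[r,"g^*"] & \scr B'\rlap.
\end{tikzcd}
\end{equation}
We call it an \emph{excision square} if $i^*$ and $j^*$ are monadic and $\scr A\to\scr A'\times_{\scr B'}\scr B$ is fully faithful. Its \emph{defect} is the endofunctor
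\[
D=\cofib(f^*f_*J\to J)\quad\text{of }\scr B,\qquad\text{where } J=\fib(\id\to j_*j^*).
\]
The following proposition is the $\odot$-construction of Land and Tamme \cite{LT}; a categorical version appears in \cite{BKRS}. We need it for dualizable $\infty$-categories and with an explicit error term, so we include the proof.

\begin{proposition}\label{prop:odot}
For an excision square \eqref{eqn:square}, the functor $j^*$ is a composite of monadic functors
\[
\scr B\xrightarrow{v^*}\scr Q\xrightarrow{u^*}\scr B'
\]
with the following properties.
\begin{enumerate}
\item The fiber of $v_*v^*\to j_*j^*$ is $D$.
\item For every localizing invariant $E$, the total cofiber of $E$ applied to \eqref{eqn:square} is the cofiber of $E(u^*)$.
\end{enumerate}
In particular, if $D=0$, then $E$ takes \eqref{eqn:square} to a cartesian square.
\end{proposition}

\begin{proof}
Let $\scr L$ be the $\infty$-category of triples $(a',b,\phi)$ with $a'\in\scr A'$, $b\in\scr B$, and $\phi\colon g^*a'\to j^*b$. Colimits in $\scr L$ are computed componentwise, and its mapping complexes are the pullbacks
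\begin{equation}\label{eqn:lax}
\hom(a_1',a_2')\times_{\hom(g^*a_1',j^*b_2)}\hom(b_1,b_2).
\end{equation}
Let $\rho\colon\scr L\to\scr B$ be the projection, and put
\[
t(a')=(a',0,0),\quad s(b)=(0,b,0),\quad s'(b)=(g_*j^*b,b,\text{counit}),\quad\iota(a)=(i^*a,f^*a,\id).
\]
By \eqref{eqn:lax}, we have adjunctions $s\dashv\rho\dashv s'$, and the right adjoints of $t$ and $\iota$ are
\[
t^R(a',b,\phi)=\fib(a'\to g_*j^*b),\qquad\iota^R(a',b,\phi)=i_*a'\times_{f_*j_*j^*b}f_*b.
\]
Hence $t\oplus s\colon\scr A'\times\scr B\to\scr L$ is monadic, $\scr L$ is dualizable, and $\scr A'\xrightarrow t\scr L\xrightarrow\rho\scr B$ is an exact sequence.

The functor $\iota$ is fully faithful and strongly continuous. Let $\pi\colon\scr L\to\scr Q$ be the quotient by its image. It is strongly continuous, since $\pi^R\pi=\cofib(\iota\iota^R\to\id)$. Put $v^*=\pi s$. The functor $\gamma(a',b,\phi)=\cofib(\phi)$ kills the image of $\iota$, so $\gamma=u^*\pi$ for a functor $u^*$ with $u^*v^*=j^*$. The images of $s$ and $ti^*$ generate $\scr L$, and there is a fiber sequence $sf^*\to\iota\to ti^*$. Thus $v^*$ is monadic. So is $u^*$, because $v_*u_*=j_*$.

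Let $\scr L'$ be the $\infty$-category of triples $(a',b',g^*a'\to b')$, and let $\scr L\to\scr L'$ be induced by $j^*$. The functor $\cofib\colon\scr L'\to\scr B'$ has the fully faithful right adjoint $b'\mapsto(0,b',0)$, and its kernel is a copy of $\scr A'$. The square \eqref{eqn:square} factors as
\[
\begin{tikzcd}
\scr A\ar[r,"\iota"]\ar[d] & \scr L\ar[r,"\rho"]\ar[d] & \scr B\ar[d]\\
\scr A'\ar[r] & \scr L'\ar[r,"\rho"] & \scr B'\rlap,
\end{tikzcd}
\]
where the lower left arrow is the inclusion of this kernel. The two functors $\rho$ are localizations with the same kernel, so $E$ takes the right square to a cartesian square. The left square induces $u^*$ on horizontal quotients. This proves (2).

For (1), let $b\in\scr B$ and let $M$ be the fiber of $sb\to\gamma^R\gamma sb$. By \eqref{eqn:lax}, the complex $\hom(ta',sb)$ can be computed in $\scr L'$, so it maps by an equivalence to $\hom(\gamma ta',\gamma sb)$. Thus $t^RM=0$, which means that $M\simeq s'\rho M=s'Jb$. Since $\gamma^R$ factors through $\pi^R$, the fiber of $\pi^R\pi sb\to\gamma^R\gamma sb$ is
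\[
\pi^R\pi M=\cofib(\iota\iota^Rs'Jb\to s'Jb).
\]
Now apply $\rho$. The first map becomes $v_*v^*b\to j_*j^*b$. The second becomes the counit of the adjunction between $\rho\iota=f^*$ and $\iota^Rs'=f_*$, evaluated at $Jb$. This proves (1). If $D=0$, the two monads agree and $u^*$ is an equivalence.
\end{proof}

\begin{corollary}\label{cor:excision}
Let \eqref{eqn:square} be an excision square in which $\scr B$ is $N$-approximable and $j_*j^*$ is right $t$-exact. Suppose that $D(\scr B_{\geq0})\subset\scr B_{\geq n}$ for some $n>N$. If $E$ is $\ell$-connective, then the total cofiber of $E$ applied to the square is $(n-N+\ell-1)$-connective.
\end{corollary}

\begin{proof}
The functor $v_*v^*$ is an extension of $j_*j^*$ by $D$, so it is right $t$-exact. By Lemma~\ref{lem:monad}, $\scr Q$ is $N$-approximable. The functor $F=\fib(\id\to u_*u^*)$ satisfies $v_*Fv^*=D$. Since $\scr Q_{\geq0}$ is generated under colimits by $v^*(\scr B_{\geq0})$, we get $F(\scr Q_{\geq0})\subset\scr Q_{\geq n}$. Now apply Theorem~\ref{thm:conn} to $u^*$.
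\end{proof}

\begin{example}\label{ex:alg}
Let $\X$ be noetherian of finite cohomological dimension, and let $A=A'\times_{B'}B$ be a pullback of associative algebras in $\QCoh(\X)$. Extension of scalars makes the four module categories into an excision square. All the functors in the proof of Proposition~\ref{prop:odot}, including the right adjoints, are then $\QCoh(\X)$-linear. So the monad associated with $\QCoh(\X)\to\Mod_B\to\scr Q$ is given by an algebra $C$, we have $\scr Q=\Mod_C$, and $u^*$ is induced by a map of algebras $C\to B'$. If $J$ denotes the fiber of $B\to B'$, then the fiber of $C\to B'$ is $\cofib(B\otimes_AJ\to J)$.
\end{example}

Theorem~\ref{thm:conn} only concerns highly connected maps. For truncating invariants, we can lower the connectivity one step at a time, by iterating the argument that proves nil-invariance in \cite{LT}.

\begin{theorem}\label{thm:nil}
Let $\X$ be noetherian of finite cohomological dimension and let $E$ be truncating. Let $A\to B$ be a map of connective associative algebras in $\QCoh(\X)$ such that $\pi_0A\to\pi_0B$ is surjective with nilpotent kernel. Then $E(A)\to E(B)$ is an equivalence.
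\end{theorem}

\begin{proof}
For $n\geq0$, let $(*_n)$ be the statement that $E(A)\simeq E(\tau_{\leq n}A)$ for every connective algebra $A$. It implies that $E$ inverts every map of connective algebras with $(n+1)$-connective fiber. If $\QCoh(\X)$ is $N$-approximable, then so is $\Mod_A$ by Lemma~\ref{lem:monad}. As $E$ is $\ell$-connective for all $\ell$, Theorem~\ref{thm:conn} gives $(*_N)$.

Assume $(*_n)$. Let $A=B\times_{B\oplus M[1]}B$ be a square-zero extension of a connective algebra $B$ by an $n$-connective bimodule $M$, and let $C$ be the algebra of Example~\ref{ex:alg}. The map $B\otimes_AM\to M$ is a map of $n$-connective objects that is surjective on $\pi_n$. Hence both maps in
\[
C\to B\oplus M[1]\to B
\]
have $(n+1)$-connective fiber, and $E$ inverts them. Since $E$ inverts the first, it takes the square defining $A$ to a cartesian square. Since it inverts the second, it inverts both sections $B\to B\oplus M[1]$. Therefore $E(A)\simeq E(B)$.

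For $n\geq1$, the map $\tau_{\leq n}A\to\tau_{\leq n-1}A$ is such a square-zero extension \cite[Corollary 7.4.1.28]{HA}, so $(*_n)$ implies $(*_{n-1})$. Thus $(*_0)$ holds, and we may assume that $A$ and $B$ are discrete. Then $A\to B$ is a finite composite of square-zero extensions by discrete bimodules \cite[Theorem 7.4.1.26]{HA}, and the previous paragraph applies with $n=0$.
\end{proof}

\section{Descent for blowups}\label{sec:blowup}

Let $\X$ be noetherian of finite cohomological dimension, let $\Z\subset\X$ be a closed substack with ideal $\sI$, and let
\[
f\colon\Y=\Proj\bigoplus_{i\geq0}\sI^i\to\X
\]
be the blowup. We put $\sI^i=\sO_\X$ for $i\leq0$. The sheaf $\sO(1)$ is the ideal of the exceptional divisor $\W$, so there are multiplicative maps $f^*\sI^i\to\sO(i)$ for all $i\in\ZZ$.

For $m\geq0$, consider the following sheaves of matrix algebras, where $0\leq i,j\leq m$:
\[
A_m=(\sI^{i-j})_{i,j}\subset M_{m+1}(\sO_\X),\qquad B_m=(\sO(i-j))_{i,j}.
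\]
The algebra $A_m$ is a relative of the Auslander algebras used for categorical resolutions in \cite{KL}. Let $e_0,\dotsc,e_m$ be the diagonal idempotents. The algebra $B_m$ is the endomorphism algebra of $\bigoplus_i\sO(i)$ on $\Y$, and we identify $\Mod_{B_m}$ with $\QCoh(\Y)$ by $L\mapsto e_0L$. The map $f^*A_m\to B_m$ gives an adjunction
\[
\phi^*\colon\Mod_{A_m}\rightleftarrows\QCoh(\Y):\!\phi_*,\qquad\phi^*(A_me_j)=\sO(-j),\qquad\phi_*L=\bigoplus_{i=0}^mf_*L(i).
\]
The functor $\phi^*$ is strongly continuous and right $t$-exact. The next lemma says that it is close to being a localization.

\begin{lemma}\label{lem:window}
For every $n$ there exists $m$ such that the cofiber of $\phi^*\phi_*L\to L$ is $n$-connective for all $L\in\QCoh(\Y)_{\geq0}$.
\end{lemma}

\begin{proof}
Both functors commute with smooth base change, so we may assume that $\X=\Spec S$. Let $I\subset S$ be the ideal and $\scr R=\bigoplus_{i\geq0}I^i$ its Rees algebra. Choose generators $g_0,\dotsc,g_h$ of $I$, and cover $\Y$ by the corresponding affine charts. By the Čech resolution, $L$ is a finite extension of objects $\nu_*\nu^*L[-q]$, where $0\leq q\leq h$ and $\nu\colon V\to\Y$ is an intersection of charts. The $\infty$-category $\QCoh(V)_{\geq0}$ is generated under colimits by $\sO_V$. After replacing $n$ by $n+h$, it therefore suffices to treat each of the finitely many sheaves $L=\nu_*\sO_V$, for all sufficiently large $m$.

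Let $\scr M$ be the abelian category of families $W=(W_i)_{i\geq0}$ of $S$-modules with associative and unital bilinear pairings $I^{i-j}\times W_j\to W_i$ for all $i,j\geq0$. There are two exact functors on $\scr M$. The pairings with $i\geq j$ make $W$ a graded $\scr R$-module, which has an associated sheaf $\widetilde W$ on $\Y$. The components $W_i$ with $i\leq m$ form an $A_m$-module $W_{\leq m}$. The object $P_j=(I^{i-j})_{i\geq0}$ corepresents $W\mapsto W_j$ and is finitely generated over $\scr R$. We have $\widetilde{P_j}=\sO(-j)$, and $(P_j)_{\leq m}=A_me_j$ if $j\leq m$. Thus $\phi^*(P_{\leq m})\simeq\widetilde P$, naturally in direct sums $P$ of objects $P_j$ with $j\leq m$.

Now take $W_i=\Gamma(V,\sO(i))$, so that $\widetilde W=L$ and $W_{\leq m}=\phi_*L$. Choose a surjection from a polynomial ring $S[z]=S[z_1,\dotsc,z_b]$ onto $\Gamma(V,\sO)$. Then $S[z]$ acts on $W$, and $W$ is generated by $1\in W_0$ as a module over the noetherian ring $\scr R[z]$. An object of $\scr M$ with $S[z]$-action that is finitely generated over $\scr R[z]$ is a quotient of a finite sum of objects $P_j[z]$, and the kernel is again finitely generated. Hence $W$ has a resolution by such finite sums. Forgetting the action of $S[z]$, we get a resolution in $\scr M$ in which each term is a direct sum of objects $P_j$ \emph{with $j$ bounded}.

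Let $F$ be the part of this resolution in homological degrees $\leq n$, and let $m$ be at least as large as every $j$ that occurs in $F$. By exactness of the two functors, the maps $F_{\leq m}\to\phi_*L$ and $\widetilde F\to L$ have $(n+1)$-connective cofibers. The second map is the composite
\[
\phi^*(F_{\leq m})\to\phi^*\phi_*L\to L.
\]
The first arrow has $(n+1)$-connective cofiber because $\phi^*$ is right $t$-exact. So the second arrow does too.
\end{proof}

\begin{proposition}\label{prop:blowup}
Let $E$ be a connective localizing invariant, and let $\Phi_r$ be the total cofiber associated with the blowup $f$ as in Theorem~\ref{thm:pro}. For every $q\in\ZZ$, there exists $c$ such that $\pi_q\Phi_{r+c}\to\pi_q\Phi_r$ is zero for all $r\geq1$.
\end{proposition}

\begin{proof}
Suppose that $E$ is $\ell$-connective and that $\QCoh(\Y)$ is $N$-approximable. Choose $n>N$ with $n-N+\ell-1>q$, and choose $m$ as in Lemma~\ref{lem:window}. Write $A=A_m$, $B=B_m$, and $M=M_{m+1}(\sO_\X)$. We show that $c=2m$ works for all large $r$. Enlarging $c$ then takes care of the remaining values of $r$.

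For an ideal $J$ in a sheaf of algebras $C$, let $E(C,J)$ be the fiber of $E(C)\to E(C/J)$. Then $\Omega\Phi_r$ is the cofiber of
\[
f^*\colon E(\sO_\X,\sI^r)\to E(\sO_\Y,\sO(r)).
\]
For $r\geq m$, the algebra $A$ has the two-sided ideals
\[
J_r=(\sI^{r+i-j})_{i,j}\qquad\text{and}\qquad J_r'=(\sI^r)_{i,j},
\]
and they satisfy
\begin{equation}\label{eqn:inter}
J_{r+m}\subset\sI^rA\subset J_r,\qquad J'_{r+m}\subset\sI^rA\subset J'_r.
\end{equation}
Consider the following diagram of towers of spectra:
\[
\begin{tikzcd}
E(\sO_\X,\sI^r)\ar[r,"\alpha"] & E(A,\sI^rA)\ar[r,"\beta"]\ar[d,"\beta'"'] & E(A,J_r)\ar[r,"\gamma"] & E(B,B(r))\\
& E(A,J'_r)\ar[r,"\gamma'"] & E(M,J'_r)\rlap. &
\end{tikzcd}
\]
Here $\alpha$ is induced by the left adjoints of the functors $L\mapsto e_0L$ on modules over $A$ and over $A/\sI^rA$. The map $\gamma$ is induced by $\phi^*$, and the other maps by extension of scalars. Passing to right adjoints, one sees that $\gamma'\beta'\alpha$ is the Morita equivalence, and that $\gamma\beta\alpha$ is $f^*$ under our identification of $\Mod_B$ with $\QCoh(\Y)$. We make three observations.

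First, \emph{the $m$-fold transition maps of the towers $\cofib(\beta)$ and $\cofib(\beta')$ are null.} Indeed, $\cofib(\beta)$ is the fiber of $E(A/\sI^rA)\to E(A/J_r)$. By \eqref{eqn:inter}, the transition map from $r+m$ to $r$ factors through the fiber of the identity of $E(A/J_{r+m})$. The same argument applies to $\beta'$.

Second, \emph{$\gamma'$ is an equivalence.} We have $A=A/J'_r\times_{M/J'_r}M$, so the module categories form an excision square. The last column of $A$ is full, that is, $Ae_m=Me_m$. Every $M$-module has the form $L=Me_m\otimes L_0$ with $L_0\in\QCoh(\X)$, and so $M\otimes_AL\to L$ is an equivalence. Hence the defect is zero and Proposition~\ref{prop:odot} applies.

Third, \emph{$\cofib(\gamma)$ is $q$-connective for large $r$.} Consider the square
\[
\begin{tikzcd}
\Mod_A\ar[r,"\phi^*"]\ar[d] & \Mod_B\simeq\QCoh(\Y)\ar[d,"j^*"]\\
\Mod_{A/J_r}\ar[r] & \Mod_{B/B(r)}\simeq\QCoh(\W_r)\rlap.
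\end{tikzcd}
\]
Its vertical functors are monadic. Full faithfulness of the functor to the pullback means that the square of unit maps is cartesian, and this can be checked on the generators $A\otimes L_0$. By the projection formula, it amounts to the map $J_r\to f_*B(r)$ being an equivalence. This holds for large $r$, since $\sI^i\to f_*\sO(i)$ is an equivalence for $i\gg0$ by Serre's theorems. So we have an excision square. The functor $j_*j^*=\sO_{\W_r}\otimes-$ is right $t$-exact, and the defect is
\[
D(L)=\cofib\bigl(\phi^*\phi_*(L(r))\to L(r)\bigr).
\]
By Lemma~\ref{lem:window}, $D$ takes connective objects to $n$-connective objects. By Corollary~\ref{cor:excision}, the total cofiber $\Sigma\cofib(\gamma)$ is $(q+1)$-connective.

Since $\gamma'$ and $\gamma'\beta'\alpha$ are equivalences, we have $\cofib(\alpha)\simeq\Omega\cofib(\beta')$. By the first observation, the $2m$-fold transition maps of $\cofib(\beta\alpha)$ vanish on homotopy groups. By the third, the map
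\[
\pi_{q-1}\cofib(\beta\alpha)\to\pi_{q-1}\cofib(\gamma\beta\alpha)=\pi_q\Phi_r
\]
is surjective for large $r$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pro}]
The last assertion is Proposition~\ref{prop:blowup}. The general case follows by flatification, as in \cite{KST}. Let $\fU=\X\smallsetminus\Z$, and consider stacks $\fT$ that are proper and representable over $\X$ and isomorphic to $\X$ over $\fU$. They have finite cohomological dimension. Call a map between such stacks \emph{good} if it induces pro-isomorphisms on the homotopy groups of the towers
\[
\{\fib(E(\fT)\to E(\fT\times_\X\Z_r))\}_r.
\]
We must show that $f$ is good.

Up to pro-equivalence, the tower of infinitesimal neighborhoods of a closed substack depends only on its support. By Proposition~\ref{prop:blowup}, a blowup of $\fT$ is thus good if its center has support $\fT\smallsetminus\fU$. Now let $\fT'\to\fT$ be the blowup of any ideal $\scr J$ that is trivial on $\fU$. The blowup $\fT''$ of $\fT$ in $\sI\scr J$ is also the blowup of $\fT'$ in $\sI\sO_{\fT'}$. Both $\fT''\to\fT$ and $\fT''\to\fT'$ are good, hence so is $\fT'\to\fT$.

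Rydh's flatification theorem \cite[Theorems A and 1.1]{Rydh} states that a proper morphism of noetherian stacks acquires a flat strict transform after a sequence of blowups of the base with centers outside the flat locus. Apply it to the pullback of $f$ to the blowup of $\X$ in $\Z$. We obtain a good map $\X'\to\X$, with $\fU$ dense in $\X'$, over which the strict transform of $\Y$ is flat. A proper flat representable morphism that is an isomorphism over a dense open substack is an isomorphism. So $\X'\to\X$ factors through $\Y$. Repeating the argument for $\X'\to\Y$, we get maps
\[
\Y'\to\X'\to\Y\to\X
\]
in which both composites of two consecutive arrows are good. Hence all three arrows are good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cdh}]
Nil-invariance is a special case of Theorem~\ref{thm:nil}. It implies that the tower $\Phi_r$ of an abstract blowup square is constant, so $\Phi_1=0$ by Theorem~\ref{thm:pro}.

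For an open substack $\fU\subset\X$ with complement $\Z$, restriction is a strongly continuous localization $\QCoh(\X)\to\QCoh(\fU)$. Its kernel $\QCoh_\Z(\X)$ is a retract of $\QCoh(\X)$, and hence dualizable. This kernel does not change when $\X$ is replaced by a representable étale neighborhood of $\Z$ \cite[\S5]{HR17}, which gives the assertion on Nisnevich squares.
\end{proof}

\begin{remark}
Some hypothesis on $E$ is needed in Theorem~\ref{thm:pro}, already for schemes. Consider the finite map
\[
A=\Q[x,\eta]/(\eta^2)\to B=\Q[x,\epsilon]/(\epsilon^2),\qquad\eta\mapsto x\epsilon,
\]
with $\sI=(x)$. Hochschild homology is bigraded by the degree $a$ in $x$ and the degree $w$ in $\epsilon$. For $a<w$, the terms $\HH(A)$ and $\HH(A/x^r)$ vanish, so in that bidegree $\Omega\Phi_r$ is
\[
\fib\bigl(\HH(\Q[x])\to\HH(\Q[x]/x^r)\bigr)_a\otimes\HH(\Q[\epsilon]/\epsilon^2)_w.
\]
The second factor is nonzero for odd $w$. Using the class of $x^{r'}$ and an odd $w>r'$, we see that $\pi_*\Phi_{r'}\to\pi_*\Phi_r$ is nonzero for all $r'\geq r$. So the theorem fails for $E=\bigoplus_{j\in\ZZ}\HH[j]$. In particular, the extension to arbitrary localizing invariants mentioned in the introduction of \cite{BKRS} requires a further assumption.
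\end{remark}

\section{Negative $K$-theory in characteristic zero}\label{sec:weibel}

In this section the base ring is $\Q$, and stacks are of finite type over a field $k$ of characteristic zero, with affine stabilizers. As in \cite{CHSW,KST}, we argue by induction using descent. For this we need to know that $e$ drops on the exceptional locus of a resolution, although new unipotent stabilizers appear there, and that $e$ controls the effect of nilpotents on $K$-theory.

\begin{lemma}\label{lem:group}
If $H\subset G$ are linear algebraic groups in characteristic zero, then
\[
\dim H+\dim R_uH\leq\dim G+\dim R_uG.
\]
Consequently, if $g\colon\fT\to\X$ is representable, $\fT$ is nonempty, and $\dim_t\fT<\dim_{g(t)}\X$ for all $t$, then $d(\fT)<d(\X)$ and $e(\fT)<e(\X)$.
\end{lemma}

\begin{proof}
Choose a faithful representation of the reductive group $G/R_uG$. Its trace form is nondegenerate, so it defines a symmetric bilinear form on $\Lie G$ with radical $\Lie R_uG$. The group $R_uH$ acts trivially on the $H$-composition factors of this representation. Hence $\Lie R_uH$ lies in the orthogonal of $\Lie H$, which has dimension at most $\dim G-\dim H+\dim R_uG$. The last assertion follows because $G_t\subset G_{g(t)}$.
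\end{proof}

\begin{lemma}\label{lem:strata}
Every nonempty reduced closed substack of $\X$ has a nonempty open substack $\fS$ with the following properties, for some integers $c,u\geq0$ with $c+u\leq e(\X)$.
\begin{enumerate}
\item Every point of $\fS$ is in the image of a smooth map $V\to\X$, with $V$ affine, such that the preimage of $\fS$ is the zero set of $c$ functions on $V$.
\item The inertia of $\fS$ is affine over $\fS$, and $\fS$ has cohomological dimension at most $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with an irreducible open substack $\fS$ with generic point $x$, and put $c=\dim_x\X-\dim\fS$ and $u=\dim R_uG_x$. On a smooth atlas of $\X$, the local ring at a generic point of the preimage of $\fS$ has dimension $c$. A system of parameters gives (1) after shrinking $\fS$, and (1) persists under further shrinking.

We may then assume that $\fS$ is a gerbe over an integral affine scheme $S$ \cite[Tag 06RC]{Stacks}. In particular $\dim\fS=\dim S-\dim G_x$, so $c+u\leq e(\X)$. The gerbe becomes neutral over a finite extension of the function field of $S$. By spreading out and shrinking $S$, we find a finite étale cover $T\to S$ with $\fS_T=\mathbf B_TG$. Here $G$ is an affine group scheme that is an extension of a linearly reductive group scheme by an iterated extension of $u$ copies of $\G_a$. In characteristic zero, $\G_a$ has cohomological dimension $1$. By the Hochschild--Serre spectral sequence, $\fS_T$ has cohomological dimension at most $u$. So does $\fS$, since $\sO_S\to\sO_T$ is split by a multiple of the trace.
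\end{proof}

\begin{proposition}\label{prop:nilK}
For every $s\geq0$, the fiber of $K(\A^s\times\X)\to K(\A^s\times\X_{\mathrm{red}})$ is $(1-e(\X))$-connective.
\end{proposition}

\begin{proof}
Write $e=e(\X)$, and take Hochschild and cyclic homology over $\Q$. By Goodwillie's theorems \cite{Go85,Go86}, both $\HP$ and the fiber of $K\to\HC^-$ are truncating on $\Q$-linear categories. By Theorem~\ref{thm:nil} and the fiber sequence $\Sigma\HH_{hS^1}\to\HC^-\to\HP$, the relative $K$-theory in question is the suspension of the homotopy orbits of relative Hochschild homology. Moreover $\HH(\A^s\times\X)=\HH(\A^s_\Q)\otimes\HH(\X)$, and the first factor is connective. It therefore suffices to show that the fiber of $\HH(\X)\to\HH(\X_{\mathrm{red}})$ is $(-e)$-connective.

The trace of the identity is a localizing invariant of dualizable $\infty$-categories \cite{HSS}, so it is Efimov's extension of $\HH$. We compute it as in \cite{BZN}. Since $\QCoh(\X)$ is dualizable, its tensor square is $\QCoh(\X\times_\Q\X)$. By base change along the diagonal $\Delta$, the object $\Delta_*\sO$ and the functor $\Gamma(\X,\Delta^*(-))$ are the coevaluation and evaluation of a self-duality. Hence $\HH(\X)=\Gamma(L\X,\sO)$, compatibly with pullback, where $L\X$ is the derived self-intersection of $\Delta$.

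The projection $L\X\to\X$ is representable and its classical truncation is the inertia stack. The map $L\X_{\mathrm{red}}\to L\X$ is a closed immersion. Let $M\in\QCoh(\X)$ be the fiber of the map between the pushforwards of the two structure sheaves. We must show that $\Gamma(\X,M)$ is $(-e)$-connective. We prove by noetherian induction that this holds for the sections $\Gamma_\Z(\X,M)$ with support in any reduced closed substack $\Z$.

Choose $\fS\subset\Z$ as in Lemma~\ref{lem:strata}, and put $\Z'=\Z\smallsetminus\fS$ and $\X'=\X\smallsetminus\Z'$. There is a fiber sequence
\[
\Gamma_{\Z'}(\X,M)\to\Gamma_\Z(\X,M)\to\Gamma(\X',M'),
\]
where $M'\in\QCoh(\X')$ is the local cohomology complex of $M$ along $\fS$. Over $\fS$ both loop stacks become affine. By base change, $M\otimes\sO_\fS$ is the fiber of a map of connective algebras that is surjective on $\pi_0$, so it is connective. It follows that $M\otimes C$ is connective on $V$ for every bounded connective coherent complex $C$ supported over $\fS$, where $V$ is a chart as in Lemma~\ref{lem:strata}(1). If $g_1,\dotsc,g_c$ are the functions on $V$ given there, then
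\[
M'|_V=\colim_n\mathrm{Kos}(g_1^n,\dotsc,g_c^n)[-c]\otimes M|_V,
\]
with the Koszul complex placed in degrees $0,\dotsc,c$. Thus $M'$ is $(-c)$-connective. Its homotopy sheaves are filtered unions of finite extensions of $\sO_\fS$-modules, so they have no cohomology above degree $u$. Hence $\Gamma(\X',M')$ is $(-c-u)$-connective, which completes the induction.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $\Y$ is smooth over $k$, then $K(\Y)$ is connective, and $K(\Y)\simeq K(\fV)$ for every torsor $\fV\to\Y$ under a vector bundle. In particular, $K(\Y)\simeq\KH(\Y)$.
\end{lemma}

\begin{proof}
Bounded coherent complexes on $\Y$ are perfect, hence compact. They generate $\QCoh(\Y)$ by Lemmas \ref{lem:pd} and~\ref{lem:desc}. So $K(\Y)$ is the $K$-theory of a stable $\infty$-category with a bounded $t$-structure whose heart is noetherian. By \cite{Bar,AGH}, it is Quillen's connective $K$-theory of coherent sheaves.

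Homotopy invariance now follows as in \cite{Tho}. The stack $\fV$ is the complement in a projective bundle of a hyperplane subbundle, cut out by a section of $\sO(1)$. In terms of the projective bundle formula, pushforward from the hyperplane sends $\sO(-j)$ to $\sO(-j)-\sO(-j-1)$. Its cofiber is thus $K(\Y)$. By the localization sequence, this cofiber is also $K(\fV)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weibel}]
Resolution of singularities is functorial for smooth morphisms \cite{Tem}, so it applies to stacks. If $\X$ is reduced, it gives an abstract blowup square \eqref{eqn:abs} with $\Y$ smooth and with $\Z\subset\X$ and $\W\subset\Y$ nowhere dense. Since $f$ is birational, $\dim_y\Y\leq\dim_{f(y)}\X$ for all $y$. By Lemma~\ref{lem:group}, each of the stacks $\Z_r$ and $\W_r$ is either empty or has strictly smaller $d$ and $e$ than $\X$. We use this square in each of the following inductions.

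(1) We induct on $d$. By Theorem~\ref{thm:cdh}, we may assume that $\X$ is reduced, and there is an exact sequence
\[
\KH_{1-n}(\W)\to\KH_{-n}(\X)\to\KH_{-n}(\Y)\oplus\KH_{-n}(\Z).
\]
For $n>d$, the outer terms vanish by induction and Lemma~\ref{lem:smooth}.

(2) Let $N_s(\X)$ be the cofiber of the split injection $K(\X)\to K(\A^s\times\X)$. This is the value of a connective localizing invariant. We show by induction on $e$ that $N_s(\X)$ is $(1-e)$-connective. By Proposition~\ref{prop:nilK}, we may assume that $\X$ is reduced. As $N_s(\Y)=0$, the sequence \eqref{eqn:les} gives an exact sequence of pro-groups
\[
\{\pi_{1-n}N_s(\W_r)\}\to\pi_{-n}N_s(\X)\to\{\pi_{-n}N_s(\Z_r)\}.
\]
By induction, $N_s(\W_r)$ and $N_s(\Z_r)$ are $(2-e)$-connective, so the middle term vanishes for $n\geq e$. This proves the first isomorphism. The cofiber of $K(\X)\to\KH(\X)$ is the realization of a simplicial spectrum with terms $N_s(\X)$. Since $N_0(\X)=0$, this realization is $(2-e)$-connective, which proves the second.

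(3) This follows from (1) and (2). Optimality is shown in Example~\ref{ex:sharp}.

(4) For $\fT$ representable and of finite type over $\X$, consider the cofiber of $\KH(\fT)\to\KH(\fT\times_\X\fV)$. By Theorem~\ref{thm:cdh}, it is nil-invariant and takes abstract blowup squares to cartesian squares. By Lemma~\ref{lem:smooth}, it vanishes for smooth $\fT$. So it vanishes for all $\fT$, by induction on $d(\fT)$.

In \cite[\S4]{Hoy}, Weibel's $\KH$ is identified with the universal $K$-module under $K$ that is $\A^1$-invariant, Nisnevich excisive, and Bott periodic. The invariant constructed there has the same universal property, with $\A^1$-invariance strengthened to invariance under vector bundle torsors. We have just shown that Weibel's $\KH$ has the stronger property, so the two coincide.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weibel}]
In (1), we have $\dim_x[X/G]\leq\dim X-\dim G$ for all $x$, and $G_x$ is a subgroup of $G$ over an extension field. By Lemma~\ref{lem:group}, $e([X/G])\leq\dim X$.

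In (2), it suffices to show that $e(\X)=d(\X)$, and for this we may assume that $k$ is algebraically closed. Every point $y$ specializes to a closed point $x$, and then $\dim_y\X\leq\dim_x\X$. By \cite{AHR}, there is an étale map $[\Spec A/G_x]\to\X$ whose image contains $x$, and hence $y$. An étale map preserves the dimensions of the stabilizers and of their unipotent radicals. So $\dim G_y+\dim R_uG_y\leq\dim G_x$ by Lemma~\ref{lem:group}.
\end{proof}

\begin{example}\label{ex:sharp}
We show that the bound in Theorem~\ref{thm:weibel}(3) is attained for all $0\leq d\leq e$. For $e=d$ this is classical: the boundary of the algebraic $(d+1)$-simplex has $K_{-d}\neq0$.

Suppose that $u=e-d\geq1$. Let $X_0$ be an abelian variety of dimension $d$, let $X=X_0\times\Spec k[\epsilon]/(\epsilon^2)$, and let $\X=X\times\mathbf B\G_a^u$. Then $d(\X)=d$ and $e(\X)=e$. A representation of $\G_a$ is a vector space with a locally nilpotent endomorphism, and accordingly $\QCoh(\X)$ is equivalent to the $\infty$-category of complexes on $\A^u\times X$ supported on $0\times X$.

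For a localizing invariant $E$, let $NE$ be the cofiber of $E\to E(\A^1\times-)$. By excision and the projective bundle formula, the value of $E$ on $\A^1\times X$ with support in $0\times X$ is
\[
\fib\bigl(E(\PP^1\times X)\to E((\PP^1\smallsetminus0)\times X)\bigr)\simeq E(X)\oplus\Omega NE(X).
\]
Iterating, we find that $\Omega^uN^uK(X)$ is a direct summand of $K(\X)$.

The Zariski homotopy sheaves of $N^uK$ on $X$ vanish in degrees $\leq0$, because $X_0$ is regular and the nonpositive $K$-groups of rings are nil-invariant. Since $K_1(S[\epsilon]/\epsilon^2)=K_1(S)\oplus S$ for a commutative ring $S$, the homotopy sheaf in degree $1$ is $t_1\dotsm t_u\,\sO_{X_0}[t_1,\dotsc,t_u]$. The descent spectral sequence gives
\[
N^uK_{1-d}(X)\simeq H^d(X_0,\sO_{X_0})\otimes_k t_1\dotsm t_u\,k[t_1,\dotsc,t_u]\neq0.
\]
Hence $K_{1-e}(\X)\neq0$. For $u\geq2$, this group lies below degree $-d$, although $\X$ has a smooth atlas of dimension $d$.
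\end{example}

\end{document}
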